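\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{probl}[prop]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Convex functionals on the Wiener space: optimal Berry-Esseen rates, joint normality, and non-Gaussian fluctuations of directed polymers}
\end{center}
\begin{center}
Claude\\
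Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}: Let $F$ be a centered convex functional of a Gaussian field, with unit variance. No smoothness is assumed, and the chaos expansion of $F$ may be infinite. We show that the three main features of the fourth moment theory have counterparts in this setting. First, the total variation distance between $F$ and the standard Gaussian law is at most a universal constant times $E[F^3]$. Second, the distance defined by test functions with bounded second derivative is of exact order $E[F|F|]$, again with universal constants. Third, convex functionals which are separately asymptotically normal are jointly asymptotically normal. The last result gives a way of disproving central limit theorems without any exact formula. We apply it to the $(1+1)$-dimensional directed polymer with Gaussian steps in a Gaussian environment of finite range. At every temperature, including zero, the standardized free energy does not converge to the Gaussian law, and its skewness does not tend to zero.}

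\section{Introduction and main results}

Throughout the paper, $X=\{X(h):h\in\HH\}$ is an isonormal Gaussian process, $N$ is a standard Gaussian random variable with density $\phi$ and distribution function $\Phi$, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. We write $d_{TV}$ and $d_{Kol}$ for the total variation and Kolmogorov distances. For $k=2,3$ we set
\[
d_k(F,N)=\sup\big\{|E[h(F)]-E[h(N)]| : h\in\mathcal{C}^k(\R),\ \|h^{(k)}\|_\infty\leq 1\big\}.
\]
Inside a fixed Wiener chaos, normal approximation is described by the following three facts.

\begin{thm}[See \cite{NuP,BBNP,NP15,PT}]\label{t:known}
Fix $q\geq2$, and let $F_n$, $n\geq 1$, be elements of the $q$th Wiener chaos with unit variance.
\begin{enumerate}
\item $F_n$ converges in law to $N$ if and only if $E[F_n^4]\to3$.
\item In that case, $d_2(F_n,N)$ and $d_{TV}(F_n,N)$ are of exact order $\max\{|E[F_n^3]|,E[F_n^4]-3\}$.
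\item For vectors of multiple integrals of fixed orders with converging covariances, asymptotic normality of the components implies asymptotic normality of the vector.
\end{enumerate}
\end{thm}

Point 1 is due to Nualart and Peccati, and Point 3 to Peccati and Tudor. Point 2 was proved by Bierm\'e, Bonami, Nourdin and Peccati \cite{BBNP} for $d_2$, and by Nourdin and Peccati \cite{NP15} for $d_{TV}$. It has since been refined into Edgeworth expansions \cite{MPS,Man} and optimal rates for densities of vectors \cite{CCL}.

These results concern polynomials of bounded degree, and Point 1 already fails for a sum of two chaoses \cite{BKS}. For functionals with an infinite chaos expansion, the standard tools are sufficient conditions, such as chaos-by-chaos criteria \cite[Theorem 6.3.1]{NPbook} and second order Poincar\'e inequalities \cite{Cha}. They give no information when their assumptions fail. In particular, they cannot show that a supremum or a free energy is \emph{not} asymptotically normal.

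\begin{probl}\label{p:main}
Is there a large natural class of Gaussian functionals, with no restriction on the chaos expansion, in which one moment decides the central limit theorem (CLT), moments give the optimal rate, and componentwise normality implies joint normality?
\end{probl}

We show that convex functionals form such a class.

\begin{defi}
We denote by $\CC$ the closure in $L^2(\Omega)$ of the set of random variables $f(X(h_1),\dots,X(h_k))$, where $k\geq1$ and $f:\R^k\to\R$ is convex and Lipschitz. The elements of $\CC$ are called \emph{convex functionals}.
\end{defi}

The set $\CC$ is a convex cone. By dominated convergence, it contains every square-integrable supremum of countably many variables $c_i+X(h_i)$. Thus it contains norms of Gaussian vectors, largest eigenvalues of symmetric Gaussian matrices, sums $\sum_k\varphi(X(h_k))$ of square-integrable terms with $\varphi$ convex, and the ground state energies and free energies of systems with Gaussian disorder.

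\begin{thm}[Optimal rates]\label{t:rates}
There exist universal constants $0<c<C<\infty$ with the following property. Let $F\in\CC$ be centered with unit variance, and set $\theta=E[F|F|]$. Then $0\leq\theta\leq1$, and
\begin{gather}
\tfrac12\,\theta\ \leq\ d_2(F,N)\ \leq\ C\theta,\label{e:d2}\\
\frac{c\,\theta}{\sqrt{\log(e/\theta)}}\ \leq\ d_{Kol}(F,N)\ \leq\ d_{TV}(F,N)\ \leq\ C\theta.\label{e:tv}
\end{gather}
If moreover $E|F|^3<\infty$, then
\begin{equation}\label{e:d3}
d_3(F,N)=\tfrac16\,E[F^3],\qquad \theta\leq C\,E[F^3],\qquad d_{TV}(F,N)\leq C\,E[F^3].
\end{equation}
\end{thm}

\begin{rem}
\begin{enumerate}
\item For standardized $F_n\in\CC$, the CLT is therefore equivalent to $E[F_n|F_n|]\to0$, and it always takes place in total variation. If the $|F_n|^3$ are uniformly integrable, it is also equivalent to $E[F_n^3]\to0$. A `third moment theorem' of this kind was found by Neufcourt and Viens \cite{NV} for quadratic variations of stationary sequences, which lie in the second chaos.
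\item The proof starts from a known consequence of Ehrhard's inequality \cite{Ehr}: $F$ has the law of a convex nondecreasing function of $N$. This fact underlies the results of \cite{Kwa,PV,Val} on medians and deviations. The inequality $E[F^3]\geq0$ then follows from van Zwet's theory \cite{vZ}; see also \cite{WKC}. The identity in (\ref{e:d3}) is obtained by adding a classical crossing argument \cite{KN,BV}. To our knowledge, the remaining estimates are new.
\end{enumerate}
\end{rem}

Our central result is the multidimensional statement. It rests on a different argument.

\begin{thm}[Joint normality]\label{t:joint}
Fix $d\geq1$. For each $n$, let $F_n^1,\dots,F_n^d\in\CC$ be centered. Assume that their covariance matrix converges to $\Sigma$ and that the variables $(F_n^i)^2$ are uniformly integrable. Then the following assertions are equivalent, degenerate Gaussian laws being allowed.
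\begin{enumerate}
\item[\rm(i)] For each $i$, $F_n^i$ converges in law to $\mathscr{N}(0,\Sigma_{ii})$.
\item[\rm(ii)] The sum $F_n^1+\dots+F_n^d$ converges in law to a Gaussian random variable.
\item[\rm(iii)] The vector $(F_n^1,\dots,F_n^d)$ converges in law to $\mathscr{N}(0,\Sigma)$.
\end{enumerate}
\end{thm}

Under (i), uniform integrability is automatic. The implication (i)$\Rightarrow$(iii) is a Peccati-Tudor theorem for convex functionals. The implication (ii)$\Rightarrow$(iii) is a version of Cram\'er's decomposition theorem in which convexity replaces independence. The same proof shows that the chaos-by-chaos condition, usually only sufficient, is necessary in $\CC$. We write $J_q$ for the projection on the $q$th chaos and $\kappa_4$ for the fourth cumulant.

\begin{cor}\label{c:chaos}
Let $F_n\in\CC$ be centered with unit variance, and assume that $F_n$ converges in law to $N$. Then $\kappa_4(J_qF_n)\to0$ for every $q\geq2$.
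\end{cor}

Theorem \ref{t:joint} is a strong constraint, because a Gaussian variable which is bounded from below is constant. Deterministic inequalities between asymptotically normal convex functionals thus become equalities in the limit, up to additive constants. We use this to study a model of the Kardar-Parisi-Zhang class.

Let $V_1,V_2,\dots$ be independent copies of a centered stationary Gaussian process on $\R$ with continuous paths. Assume that its covariance $\rho$ has compact support and that $\int_\R\rho>0$. For a path $x=(x_0,\dots,x_n)$ with $x_0=x_n=0$, put
\begin{equation}\label{e:S}
S(x)=\sum_{k=1}^{n-1}V_k(x_k)-\frac12\sum_{k=1}^n(x_k-x_{k-1})^2 .
\end{equation}
The free energy at inverse temperature $\beta\in(0,\infty]$ is
\begin{equation}\label{e:T}
T_n=\frac1\beta\log\int_{\R^{n-1}}e^{\beta S(x)}dx_1\cdots dx_{n-1}\quad(\beta<\infty),\qquad T_n=\max_x S(x)\quad(\beta=\infty).
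\end{equation}
This is the point-to-point version of the polymer of Petermann \cite{Pet} and Mejane \cite{Mej}. Models of this form also describe the randomly kicked Burgers equation \cite{Bak,BL}.

\begin{thm}[No CLT for the free energy]\label{t:polymer}
Let $\beta\in(0,\infty]$ and $F_n=(T_n-E[T_n])/\sqrt{\Var(T_n)}$. Then $F_n$ does not converge in law to $N$. Moreover, $E[F_n^3]\geq0$ and $\limsup_{n\to\infty}E[F_n^3]>0$.
\end{thm}

\begin{rem}
The expected limit of $F_n$ is the standardized Tracy-Widom law. Such limits are known for exactly solvable models, see e.g.\ \cite{Joh,ACQ}, whereas confinement to a thin cylinder produces Gaussian limits \cite{CD}. No exact formula is known for (\ref{e:T}), and we are not aware of an earlier argument excluding the CLT for this model. Theorem \ref{t:polymer} does not identify a limit, and it does not exclude Gaussian behavior along a subsequence. Its proof uses the Gaussian form of the steps and does not cover lattice models.
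\end{rem}

\subsection{Plan}

Section \ref{s:prelim} collects the tools from Gaussian analysis. Section \ref{s:est} contains the estimates behind our results, the key one being Proposition \ref{p:flat}. Theorems \ref{t:rates} and \ref{t:joint} and Corollary \ref{c:chaos} are proved in Section \ref{s:proofs}, and Theorem \ref{t:polymer} in Section \ref{s:polymer}.

\section{Elements of Gaussian analysis}\label{s:prelim}

\subsection{Ehrhard's inequality}

Let $\gamma$ be the standard Gaussian measure on $\R^k$. Ehrhard's inequality \cite{Ehr} states that, for nonempty convex sets $A,B$ and $0<\lambda<1$,
\[
\Phi^{-1}\big(\gamma(\lambda A+(1-\lambda)B)\big)\geq\lambda\Phi^{-1}(\gamma(A))+(1-\lambda)\Phi^{-1}(\gamma(B)).
\]

\begin{lemma}\label{l:ehr}
Every $F\in\CC$ has the law of $g(N)$ for some convex nondecreasing $g:\R\to\R$.
\end{lemma}

\begin{proof}
Let $g(z)$ be the quantile of $F$ at level $\Phi(z)$. The epigraph of $g$ is $\{(z,t):z\leq\Phi^{-1}(P(F\leq t))\}$. If $F$ is a convex function of a finite Gaussian vector, this set is convex by Ehrhard's inequality. If $F_j\to F$ in $L^2$, the associated functions $g_j$ converge to $g$ almost everywhere. Since $g$ is monotone, it inherits their convexity.
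\end{proof}

\subsection{Adapted shifts}

Let $B=(B_t)_{0\leq t\leq1}$ be a Brownian motion in $\R^k$. Let $\A$ be the Hilbert space of progressively measurable $\R^k$-valued processes $u$ with $\|u\|_\A^2=E\int_0^1|u_t|^2dt<\infty$. For $R>0$, set
\[
\A_R=\Big\{u\in\A:\ \int_0^1|u_t|^2dt\leq R^2\ \text{ a.s.}\Big\}.
\]
With a Lipschitz function $f:\R^k\to\R$ we associate
\[
\Psi_f(u)=E\Big[f\Big(B_1+\int_0^1u_t\,dt\Big)\Big],\qquad u\in\A .
\]
The map $f\mapsto\Psi_f$ is linear, and $\Psi_f$ is convex whenever $f$ is. We use the following three facts, none of which depends on $k$.

\medskip\noindent{\it Change of measure.} If $u\in\A_R$, Girsanov's theorem provides a probability $Q$ under which $B+\int_0^\cdot u_t\,dt$ is a Brownian motion, and $E_Q[(dP/dQ)^3]\leq e^{3R^2}$. H\"older's inequality yields
\begin{equation}\label{e:gir}
|\Psi_f(u)|\leq e^{R^2}\|f(B_1)\|_{3/2},\qquad u\in\A_R .
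\end{equation}

\noindent{\it The Bou\'e-Dupuis formula} \cite{BD,Bor,Leh}. If $f$ is Lipschitz and bounded from above, then
\begin{equation}\label{e:bd}
\log E[e^{f(B_1)}]=\max_{u\in\A}\Big\{\Psi_f(u)-\frac12\|u\|_\A^2\Big\}.
\end{equation}
The maximum is attained at the F\"ollmer drift $u_t=\nabla w(t,Y_t)$, where $w(t,x)=\log E[e^{f(x+B_{1-t})}]$ and $Y$ is the strong solution of $dY_t=dB_t+\nabla w(t,Y_t)dt$, $Y_0=0$.

\medskip\noindent{\it The Clark-Ocone formula.} The process $\xi^f_t=E[\nabla f(B_1)\,|\,B_s,s\leq t]$ satisfies
\[
f(B_1)=E[f(B_1)]+\int_0^1\xi^f_t\cdot dB_t,\qquad \|\xi^f\|_\A^2=\Var f(B_1).
\]

\section{Some technical estimates}\label{s:est}

\subsection{Convex images of a Gaussian variable}

In this subsection $c$ and $C$ are universal constants. Let $g$ be convex and nondecreasing, with $E[g(N)]=0$ and $E[g(N)^2]=1$. Write
\[
g(z)=m+sz+r(z),\qquad m=g(0),\quad s=g'(0+)\geq0 .
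\]
Then $r$ is convex and nonnegative, $r(0)=0$, and $m=-E[r(N)]\leq 0$. We measure the nonlinearity of $g$ by
\[
\eps=E[|N|\,r(N)]+E[r(N)^2].
\]
Since $m$ is a median of $g(N)$, we have $|m|\leq1$. From $sz\leq g(z)+1$ we get $s\leq3$. Hence $\|r(N)\|_2\leq5$ and $\eps\leq30$. The normalization reads
\begin{equation}\label{e:var}
1=s^2+2sE[Nr(N)]+\Var\, r(N).
\end{equation}

\begin{lemma}\label{l:theta}
We have $|m|+|s-1|\leq C\eps$ and $E[g(N)|g(N)|]\geq c\,\eps$.
\end{lemma}

\begin{proof}
Let $Z=|N|$. For $z\geq0$, put $\bar r(z)=\frac12(r(z)+r(-z))$ and $\psi(z)=\frac12(g(z)-g(-z))$. Then $g(\pm z)=m+\bar r(z)\pm\psi(z)$. Below, $\bar r$ and $\psi$ are evaluated at $Z$.

We use repeatedly that two nondecreasing functions of one random variable are nonnegatively correlated. Applying this to $\bar r(z)/z$ and $z$, under the law proportional to $z\,P(Z\in dz)$, gives
\[
|m|=E[\bar r]\leq\sqrt{2/\pi}\;E[Z\bar r].
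\]
Together with (\ref{e:var}), this proves the first assertion. It also gives
\begin{equation}\label{e:cov}
\Cov(\bar r,Z)\geq(1-\tfrac2\pi)E[|N|r(N)],\qquad \Var(\bar r)\geq(1-\tfrac2\pi)E[\bar r^2]\geq\tfrac12(1-\tfrac2\pi)E[r(N)^2].
\end{equation}
Since $g(-Z)\leq m\leq0$,
\[
E[g(N)|g(N)|]=\tfrac12E[g(Z)^2-g(-Z)^2]-E[g(Z)_-^2]=2\Cov(\bar r,\psi)-E[g(Z)_-^2].
\]
We have $g(Z)\geq \bar r-E[\bar r]$, so $E[g(Z)_-^2]\leq\Var(\bar r)$. Moreover $\psi'\geq\bar r'$ and $\psi'\geq s/2$, so $\psi(z)-\frac34\bar r(z)-\frac s8z$ is nondecreasing. It follows that
\[
E[g(N)|g(N)|]\geq\tfrac12\Var(\bar r)+\tfrac s4\Cov(\bar r,Z).
\]
If $s\geq\frac12$, we conclude by (\ref{e:cov}). If $s<\frac12$, then $\|r(N)\|_2\geq1-s\geq\frac12$. In this case the first term is bounded from below by a constant, while $\eps\leq30$.
\end{proof}

\begin{lemma}\label{l:upper}
We have $d_2(g(N),N)\leq C\eps$ and $d_{TV}(g(N),N)\leq C\eps$.
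\end{lemma}

\begin{proof}
For $d_2$, it is enough to consider test functions with $h(0)=h'(0)=0$. Then
\[
|h(g(z))-h(z)|\leq|z||g(z)-z|+\tfrac12|g(z)-z|^2,
\]
where $g(z)-z=m+(s-1)z+r(z)$. The bound follows from Lemma \ref{l:theta}.

For $d_{TV}$, Lemma \ref{l:theta} allows us to assume that $s\geq\frac12$, and gives $d_{TV}(m+sN,N)\leq C\eps$. It remains to compare $N$ with $G(N)$, where $G(z)=z+r(z)/s$. Wherever $G'(z)>0$, the law of $G(N)$ has density $\phi(z)/G'(z)$ at the point $G(z)$. A change of variables therefore gives
\[
d_{TV}(G(N),N)\leq\int_\R\big(\phi(z)-\phi(G(z))G'(z)\big)_+dz .
\]
For $z>0$ we have $G(z)\geq z$ and $G'(z)\geq1$. The integrand is then at most
\[
\tfrac12\phi(z)(G(z)^2-z^2)\leq2\phi(z)(zr(z)+r(z)^2).
\]
For $z<0$ we have $z\leq G(z)\leq0$, and the integrand is at most $\phi(z)(1-G'(z))\leq2\phi(z)|r'(z)|$. Finally, $\int_{-\infty}^0|r'|\phi=\int_{-\infty}^0|z|r(z)\phi(z)dz$ by integration by parts.
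\end{proof}

\begin{lemma}\label{l:kol}
If $\delta=d_{Kol}(g(N),N)$, then $\eps\leq C\delta\sqrt{\log(e/\delta)}$.
\end{lemma}

\begin{proof}
We may assume that $\delta>0$ is small. Since $|\Phi(g(z))-\Phi(z)|\leq\delta$, we have $|g(z)-z|\leq C\delta$ on $[-1,1]$. Hence $|m|\leq C\delta$. By convexity $g(0)-g(-1)\leq s\leq g(1)-g(0)$, so $|s-1|\leq C\delta$ as well.

Put $\eps_\pm=E[|N|r(N)\mathbf{1}_{\{\pm N>0\}}]$. For $z<0$ we have $r(z)\leq s|z|$. With $L=2\sqrt{\log(e/\delta)}$, this gives
\[
\eps_-\leq L|m|+sE[N^2\mathbf{1}_{\{N<-L\}}]\leq CL\delta .
\]
By (\ref{e:var}), $2s\eps_++E[r(N)^2]=1-s^2+m^2+2s\eps_-\leq CL\delta$.
\end{proof}

\subsection{The variational formula in the limit}

From now on, $f_n:\R^{k_n}\to\R$ are Lipschitz functions and $B$ is a Brownian motion of dimension $k_n$. Neither $k_n$ nor the Lipschitz constants are assumed to be bounded. Exponential moments of $f_n(B_1)$ need not converge when its law does. The next lemma shows that shifts of bounded energy nevertheless see only the limit law.

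\begin{lemma}\label{l:var}
Assume that $f_n(B_1)$ is bounded in $L^2$ and converges in law to $\nu$. Set
\[
\Lambda=\log\int_\R e^x\,\nu(dx)\in(-\infty,\infty],\qquad \Lambda_{n,R}=\sup_{u\in\A_R}\Big\{\Psi_{f_n}(u)-\frac12\|u\|_\A^2\Big\}.
\]
Then $\limsup_n\Lambda_{n,R}\leq\Lambda$ for every $R$, and $\lim_{R\to\infty}\liminf_n\Lambda_{n,R}=\Lambda$.
\end{lemma}

\begin{proof}
Let $K>0$ and $\tilde f_n=(f_n\wedge K)\vee(-K)$. Then $\|(f_n-\tilde f_n)(B_1)\|_{3/2}\leq CK^{-1/3}$. By (\ref{e:gir}) and (\ref{e:bd}),
\[
\Lambda_{n,R}\leq\log E[e^{\tilde f_n(B_1)}]+Ce^{R^2}K^{-1/3}.
\]
Letting $n\to\infty$ and then $K\to\infty$ proves the first assertion.

For the second one, let $f=f_n\wedge K$ and $Z=E[e^{f(B_1)}]$. By Jensen's inequality, $Z\geq c>0$. Let $u$, $w$ and $Y$ be associated with $f$ as in (\ref{e:bd}). Then $\frac12\|u\|_\A^2\leq K-\log Z$. Let $\tau$ be the first time at which $\int_0^t|u_s|^2ds$ reaches $R^2$, with $\tau=1$ if there is no such time. Put $u'_t=u_t\mathbf{1}_{\{t\leq\tau\}}$ and $Y'=B+\int_0^\cdot u'_t\,dt$. Then $u'\in\A_R$ and $P(Y\neq Y')\leq C_KR^{-2}$.

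By the formulas of Girsanov and It\^o, the laws of $Y$ and $Y'$ have densities $e^{w(1,\omega_1)}/Z$ and $e^{w(\tau,\omega_\tau)}/Z$ with respect to the Wiener measure, $\tau$ being viewed as a function of the path $\omega$. Both densities are at most $e^K/Z$. Hence $\|f(Y_1)\|_2+\|f(Y'_1)\|_2\leq C_K$, and the Cauchy-Schwarz inequality gives $|\Psi_f(u)-\Psi_f(u')|\leq C_K/R$. Since $f_n\geq f$ and $\|u'\|_\A\leq\|u\|_\A$,
\[
\Lambda_{n,R}\geq\log E[e^{f_n(B_1)\wedge K}]-C_K/R .
\]
Let $n$, then $R$, then $K$ tend to infinity.
\end{proof}

\subsection{Flat sequences}

\begin{defi}
A sequence of convex Lipschitz functions $f_n$ with $E[f_n(B_1)]=0$ is \emph{flat} if, for every $R>0$,
\[
\omega_R(f_n):=\sup_{v\in\A_R}\big\{\Psi_{f_n}(v)+\Psi_{f_n}(-v)\big\}\longrightarrow0 .
\]
\end{defi}

By convexity, the quantity between braces is nonnegative. The next two propositions show that flatness characterizes asymptotic normality. The use of (\ref{e:bd}) to exploit convexity goes back to Borell \cite{Bor}; see also \cite{Leh,WKC}.

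\begin{prop}\label{p:flat}
Let $f_n$ be convex and Lipschitz. Assume that $f_n(B_1)$ is centered, bounded in $L^2$, and converges in law to $\mathscr{N}(0,s^2)$ for some $s\geq0$. Then $(f_n)$ is flat.
\end{prop}

\begin{proof}
Write $\Psi_n=\Psi_{f_n}$, and fix $R,\lambda>0$. Lemma \ref{l:var} applies to both $\lambda f_n$ and $-\lambda f_n$, with the same value $\Lambda=\lambda^2s^2/2$. Applied to $-\lambda f_n$, it provides $R'$ and $u_n\in\A_{R'}$ such that, for large $n$,
\begin{equation}\label{e:down}
\lambda\Psi_n(u_n)\leq-\Lambda-\tfrac12\|u_n\|_\A^2+1 .
\end{equation}
Applied to $\lambda f_n$, it gives, for large $n$,
\begin{equation}\label{e:up}
\lambda\Psi_n(u)\leq\Lambda+\tfrac12\|u\|_\A^2+1\qquad\text{for all }u\in\A_{2R+R'} .
\end{equation}
Let $v\in\A_R$. Since $\pm v$ is the midpoint of $u_n$ and $\pm2v-u_n$, convexity yields
\[
\Psi_n(v)+\Psi_n(-v)\leq\Psi_n(u_n)+\tfrac12\Psi_n(2v-u_n)+\tfrac12\Psi_n(-2v-u_n).
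\]
Insert (\ref{e:down}) and (\ref{e:up}), and use the parallelogram identity. The terms $\Lambda$ and $\|u_n\|_\A^2$ cancel, leaving
\[
\lambda\big(\Psi_n(v)+\Psi_n(-v)\big)\leq2\|v\|_\A^2+2 .
\]
Thus $\limsup_n\omega_R(f_n)\leq(2R^2+2)/\lambda$, and $\lambda$ is arbitrary.
\end{proof}

\begin{prop}\label{p:gauss}
Let $(f_n^1),\dots,(f_n^d)$ be flat sequences. Assume that the variables $f_n^i(B_1)^2$ are uniformly integrable, and that the covariance matrix of $(f_n^i(B_1))_{i\leq d}$ converges to $\Sigma$. Then this vector converges in law to $\mathscr{N}(0,\Sigma)$.
\end{prop}

\begin{proof}
Let $f$ be one of the $f_n^i$, and let $v\in\A_R$. Since $f$ is convex and $v$ is adapted,
\[
\Psi_f(\pm v)\geq\pm E\Big[\nabla f(B_1)\cdot\int_0^1v_t\,dt\Big]=\pm\langle\xi^f,v\rangle_\A .
\]
Hence $0\leq\Psi_f(v)-\langle\xi^f,v\rangle_\A\leq\omega_R(f)$.

Now fix $t\in\R^d$, with coordinates of arbitrary signs. Put $f_n=\sum_it_if_n^i$ and $\xi_n=\xi^{f_n}$. By linearity, $\Psi_{f_n}(v)=\langle\xi_n,v\rangle_\A+o(1)$ uniformly on $\A_R$. In the notation of Lemma \ref{l:var}, it follows that
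\begin{equation}\label{e:lin}
\Lambda_{n,R}=\tfrac12\|\xi_n\|_\A^2-\tfrac12\,\mathrm{dist}(\xi_n,\A_R)^2+o(1).
\end{equation}
Let $A_n=\int_0^1|\xi_{n,s}|^2ds$. Stopping $\xi_n$ when its energy reaches $R^2$ shows that $\mathrm{dist}(\xi_n,\A_R)^2\leq E[(A_n-R^2)_+]$.

The $A_n$ are uniformly integrable. Indeed, $f_n(B_1)$ is the sum of a uniformly bounded variable and of a variable with arbitrarily small $L^2$ norm. The bracket associated with the first one is bounded in $L^2$ by the Burkholder-Davis-Gundy inequality, and that of the second one is small in $L^1$.

So the distance in (\ref{e:lin}) tends to $0$ as $R\to\infty$, uniformly in $n$. By Lemma \ref{l:var}, every subsequential limit law $\nu$ of the vector satisfies
\[
\log\int e^{t\cdot x}\,\nu(dx)=\tfrac12\,t\cdot\Sigma t\qquad\text{for all }t\in\R^d .
\]
Hence $\nu=\mathscr{N}(0,\Sigma)$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

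\subsection{Proof of Theorem \ref{t:rates}}

By Lemma \ref{l:ehr}, we may take $F=g(N)$. Approximating $x|x|/2$ by $\mathcal{C}^2$ functions shows that $\theta\leq2d_2(F,N)$. Lemmas \ref{l:theta} and \ref{l:upper} then give $c\,\eps\leq\theta\leq C\eps$, as well as (\ref{e:d2}) and the upper bound in (\ref{e:tv}). With $\delta=d_{Kol}(F,N)$, Lemma \ref{l:kol} gives $\theta\leq C\delta\sqrt{\log(e/\delta)}$. In particular $\theta\leq C\sqrt\delta$, so $\log(e/\delta)\leq C\log(e/\theta)$. The lower bound in (\ref{e:tv}) follows.

To prove (\ref{e:d3}), set $\Delta(t)=E[(F-t)_+^2]-E[(N-t)_+^2]$. The first two moments of $F$ and $N$ agree, so $\Delta(\pm\infty)=0$. Moreover,
\[
\Delta''(t)=2\big(P(F>t)-P(N>t)\big)\quad\text{a.e.}
\]
This is nonpositive on the interval $\{t:g(t)\leq t\}$ and nonnegative outside it. Hence $\Delta\geq0$ outside this interval by convexity, and then inside it by concavity. For $h$ with bounded third derivative, Taylor's formula gives
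\[
E[h(F)]-E[h(N)]=\frac12\int_\R h'''(t)\Delta(t)\,dt .
\]
The supremum defining $d_3$ is therefore attained at $h(x)=x^3/6$, and $E[F^3]=3\int\Delta$.

Finally, $\Delta(0)=\theta/2$ and $|\Delta''|\leq2\delta\leq C\theta$. Thus $\Delta(t)+\Delta(-t)\geq\theta(1-Ct^2)$. Since $\Delta\geq0$, we obtain $\int\Delta\geq c\,\theta$. This proves the first inequality in (\ref{e:d3}), and the second one follows from (\ref{e:tv}). \qed

\subsection{Proof of Theorem \ref{t:joint}}

Clearly (iii) implies (i) and (ii). Changing each $F_n^i$ by at most $1/n$ in $L^2$, we may assume that $F_n^i=f_n^i(B_1)$, with $f_n^i$ convex, Lipschitz and centered.

Under (i), each sequence $(f_n^i)$ is flat by Proposition \ref{p:flat}. Under (ii), the limit is centered, and the same proposition shows that $\sum_if_n^i$ is flat. The quantity $\Psi_f(v)+\Psi_f(-v)$ is linear in $f$, and nonnegative for centered convex $f$. Hence $\omega_R(f_n^i)\leq\omega_R(\sum_jf_n^j)$, and each $(f_n^i)$ is again flat. In both cases, Proposition \ref{p:gauss} gives (iii). \qed

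\subsection{Proof of Corollary \ref{c:chaos}}

As above, we may take $F_n=f_n(B_1)$. Let $(P_t)$ be the Ornstein-Uhlenbeck semigroup. By Proposition \ref{p:flat}, the functions
\[
(x,x')\mapsto f_n\big(e^{-t}x+\sqrt{1-e^{-2t}}\,x'\big)
\]
form a flat sequence. Consider shifts $(v,0)$ with $v$ adapted to the first Brownian motion. Mehler's formula shows that $(P_tf_n)$ is flat. By Jensen's inequality, the $(P_tF_n)^2$ are uniformly integrable. Proposition \ref{p:gauss} then implies that, for every polynomial $p$, all subsequential limit laws of $p(P_1)F_n$ are Gaussian.

Given $\eta>0$, choose $p$ such that $|p(e^{-j})-\mathbf{1}_{\{j=q\}}|\leq\eta$ for all $j\geq0$. Then $\|p(P_1)F_n-J_qF_n\|_2\leq\eta$. Hence all subsequential limit laws of $J_qF_n$ are Gaussian. By hypercontractivity, $\kappa_4(J_qF_n)\to0$. \qed

\section{Application: fluctuations of a directed polymer}\label{s:polymer}

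We shall prove that $\Var(T_n)$ grows at least like a power of $n$, whereas a CLT would force it to grow more slowly than any power. In this section, constants may depend on $\beta$ and $\rho$.

\subsection{General framework}

Write $T=T_n$, $F=F_n$ and $\sigma=\sigma_n=\sqrt{\Var(T_n)}$. Fix $\ell$ such that $\rho$ vanishes outside $(-\ell,\ell)$. For $\beta<\infty$, let $\mu$ be the random probability on paths with density proportional to $e^{\beta S}$. For $\beta=\infty$, let $\mu$ be the Dirac mass at the lexicographically smallest maximizer of $S$, and use the convention $1/\beta=0$. We denote by $\PP=E[\mu(\cdot)]$ the averaged law of the path, and by $\EE$ the corresponding expectation.

By stationarity and the integrability of Gaussian suprema, $\sup_x|V_k(x)|/(1+|x|)$ has moments of all orders. Hence so does $T$. Moreover, $T$ is a supremum of countably many affine functionals of $V$. For $\beta=\infty$, restrict the maximum to rational paths. For $\beta<\infty$, use the formula $T=\sup_p\int(S-\beta^{-1}\log p)\,p\,dx$, where $p$ runs over probability densities which are step functions with rational data. Thus $T\in\CC$.

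For paths $x,a$, put $\langle x,a\rangle=\sum_{k=1}^n(x_k-x_{k-1})(a_k-a_{k-1})$ and $|a|^2=\langle a,a\rangle$. A \emph{bridge} is a path with $a_0=a_n=0$. For any deterministic path $a$, the environment $V^a_k=V_k(\cdot+a_k)$ has the same law as $V$. Let $T^a$ and $F^a$ be the variables $T$ and $F$ computed in $V^a$. They belong to $\CC$ and have the same laws as $T$ and $F$. We use two kinds of paths $a$.

\medskip\noindent{\it Bridges.} If $a$ is a bridge, a change of variables shows that $T^a+\frac12|a|^2$ is given by (\ref{e:T}) with $S(x)+\langle x,a\rangle$ in place of $S(x)$. It is therefore a convex function of $a$, and
\begin{equation}\label{e:semi}
T^{(j+1)a}-2T^{ja}+T^{(j-1)a}\geq-|a|^2,\qquad j\in\mathbb{Z}.
\end{equation}
Let $b$ be a bridge with $|b|=1$, and let $\lambda>0$. On the event $\{T^{\lambda b}-T\leq\lambda^2/4\}$ we have $\beta^{-1}\log\int e^{\beta\lambda\langle x,b\rangle}d\mu\leq3\lambda^2/4$. For $\beta=\infty$, we have instead $\lambda\langle x,b\rangle\leq3\lambda^2/4$ at the maximizer. By Markov's inequality,
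\begin{equation}\label{e:tail}
\PP(\langle x,b\rangle>\lambda)\leq P(T^{\lambda b}-T>\lambda^2/4)+e^{-\beta\lambda^2/4}.
\end{equation}

\noindent{\it Affine paths.} Let $T_m(y,z)$ be defined by (\ref{e:S})--(\ref{e:T}) for paths of length $m$ with $x_0=y$ and $x_m=z$. If $a$ is the affine path with these endpoints, then
\begin{equation}\label{e:shear}
T_m(y,z)=T_m^a-\frac{(z-y)^2}{2m}.
\end{equation}
The associated path measure is the translate by $a$ of the measure $\mu$ of length $m$ computed in $V^a$.

\medskip
Finally, we need a standard consequence of planarity:
\begin{equation}\label{e:mono}
\text{for }y>0,\text{ the function }z\mapsto T_m(y,z)-T_m(0,z)\text{ is nondecreasing.}
\end{equation}
For $\beta<\infty$, this holds because the Gaussian kernel is totally positive of order two, and this property is preserved by positive weights and by composition \cite{Kar}. The case $\beta=\infty$ follows by letting $\beta\to\infty$.

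\subsection{Estimates for the path and for the variance}

The following lemma does not use our main results. The arguments are of a familiar type, see \cite{NePi,Pet,Mej}.

\begin{lemma}\label{l:apriori}
For all large $n$ and all $m\leq n$,
\begin{equation}\label{e:max}
\EE\Big[\max_{k\leq m}|x_k|^3\Big]\leq C(\sigma_nm)^{3/2}\qquad\text{and}\qquad\sigma_n\geq c\,n^{1/5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar\sigma=\max(\sigma,1)$. By Chebyshev's inequality, the right-hand side of (\ref{e:tail}) is at most $C\bar\sigma^2\lambda^{-4}$. On the space of bridges, the linear form $x\mapsto x_k-x_j$ has norm at most $|k-j|^{1/2}$. Hence $\EE|x_k-x_j|^3\leq C(\bar\sigma|k-j|)^{3/2}$. Decomposing $[0,k]$ into dyadic intervals, we get
\[
\EE\Big[\max_{k\leq m}|x_k|^3\Big]^{1/3}\leq C\sum_{i:\,2^i\leq m}(m2^{-i})^{1/3}(\bar\sigma2^i)^{1/2}\leq C(\bar\sigma m)^{1/2}.
\]

Next, let $w=K(\bar\sigma n)^{1/2}$ with $K\geq 1$, and set
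\[
Y=\sum_{k=1}^{n-1}\int_{-w-\ell}^{w+\ell}V_k(y)\,dy,\qquad h(x)=\int_{-w-\ell}^{w+\ell}\rho(x-y)\,dy .
\]
Then $\Var(Y)\leq Cnw$ and $|h|\leq\int|\rho|$. Also $h=\int\rho>0$ on $[-w,w]$. By the first part of the proof, we can fix $K$ so large that $\EE[h(x_k)]\geq\frac12\int\rho$ for all $k$.

Under the probability proportional to $e^{tY}P$, each $V_k$ with $k<n$ is shifted by $th$. This shift increases $T$ by at least $t\int\sum_{k=1}^{n-1}h(x_k)\,d\mu$. Differentiating at $t=0+$ gives $\Cov(T,Y)\geq cn$. By the Cauchy-Schwarz inequality, $\sigma^2\geq cn/w\geq c\,(n/\bar\sigma)^{1/2}$. Thus $\bar\sigma\geq c\,n^{1/5}$, and $\bar\sigma=\sigma$ for large $n$.
\end{proof}

\subsection{Consequences of a Gaussian limit}

\begin{prop}\label{p:slow}
There exists $C_0<\infty$ with the following property. If $F_n$ converges in law to $N$ along a subsequence, then along this subsequence
\[
\limsup\ \sigma_n/\sigma_{\lfloor n/M\rfloor}\leq C_0\qquad\text{for every integer }M\geq3 .
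\]
\end{prop}

\begin{proof}
Fix $M$ and put $m=\lfloor n/M\rfloor$. All limits are taken along the given subsequence, from which we extract further subsequences when needed. We may assume that $\sigma_m/\sigma_n$ converges to some $\tau<\infty$. We must bound $\tau$ from below independently of $M$. For a set of times $I$, put
\[
\mathcal{D}(I)=\big\|F-E[F\,|\,V_k,\,k\notin I]\big\|_2 .
\]

\noindent{\it Step 1: if $a=a(n)$ are bridges with $|a|^2=O(\sigma)$, then $\|F^a-F\|_2\to0$.}
Fix an integer $J$. Each component of $(F^{ja})_{0\leq j\leq J}$ belongs to $\CC$ and converges in law to $N$. By Theorem \ref{t:joint}, every subsequential limit $(G_0,\dots,G_J)$ of this vector is centered Gaussian. By (\ref{e:semi}), the variables $G_{j+1}-2G_j+G_{j-1}$ are bounded from below. Being centered Gaussian, they vanish. Hence $G_J-G_0=J(G_1-G_0)$, and $\|G_1-G_0\|_2\leq2/J$. Since the $F^2$ are uniformly integrable, $\limsup\|F^a-F\|_2\leq2/J$. This proves the claim.

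Now apply (\ref{e:tail}) with $\lambda=\eta\sqrt\sigma$, and with $\pm b$ the unit bridge for which $\langle x,b\rangle$ is proportional to $x_m$. We obtain
\begin{equation}\label{e:small}
\PP\big(|x_m|>\eta\sqrt{\sigma m}\big)\longrightarrow0\qquad\text{for every }\eta>0 .
\end{equation}

\noindent{\it Step 2: separation.}
Let $l\in\{m,n\}$, $I\subset\{1,\dots,l\}$, $K\geq1$ and $w=K\sqrt{\sigma l}$. Let $a$ be a deterministic path with $a_k\geq2w+\ell$ for all $k\in I$. We claim that
\begin{equation}\label{e:sep}
\limsup\mathcal{D}(I)\leq\limsup\|F^a-F\|_2+2\epsilon(K),
\end{equation}
where $\epsilon(K)$ does not depend on $M$ and tends to $0$ as $K\to\infty$.

Let $\Pi$ be the conditional expectation given all the $V_k$ with $k\notin I$, and the restrictions to $[-w,w]$ of the $V_k$ with $k\in I$. Define $\Pi'$ in the same way with the intervals $[a_k-w,a_k+w]$. The two families of restrictions are independent, so $\Pi'\Pi F=E[F\,|\,V_k,\,k\notin I]$. Therefore
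\[
\mathcal{D}(I)\leq\|F-\Pi'F\|_2+\|F-\Pi F\|_2\leq\|F^a-F\|_2+\|F^a-\Pi'F^a\|_2+\|F-\Pi F\|_2 .
\]
The last two terms are equal.

To bound them, let $\tilde T$ be the free energy restricted to the paths with $|x_k|\leq w$ for all $k\in I$, and let $\tilde F=(\tilde T-E[T])/\sigma$. Bounded functions of $\tilde F$ lie in the range of $\Pi$. We have $0\leq T-\tilde T\leq\beta^{-1}\log2$ as soon as the restricted set of paths has $\mu$-measure at least $\frac12$. By (\ref{e:max}), this fails with probability at most $CK^{-3}$. Truncating $F$ and $\tilde F$ at the levels $\pm L$, we get
\[
\limsup\|F-\Pi F\|_2\leq\|(|N|-L)_+\|_2+CLK^{-3/2}.
\]
The choice $L=K$ proves (\ref{e:sep}).

\medskip\noindent{\it Step 3: the middle times.}
Let $I_2=\{m,\dots,n-m\}$ and $w=K\sqrt{\sigma n}$. Let $a$ be the bridge which equals $3w$ on $I_2$ and is affine on $[0,m]$ and on $[n-m,n]$. Then $|a|^2=18w^2/m=O(\sigma)$. By Steps 1 and 2, $\limsup\mathcal{D}(I_2)\leq2\epsilon(K)$ for every $K$. Hence
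\begin{equation}\label{e:mid}
\mathcal{D}(I_2)\longrightarrow0 .
\end{equation}

\noindent{\it Step 4: moving the starting point.}
Fix $\eta>0$ and put $y=\eta\sqrt{\sigma m}$. Let $a$ be the affine path with $a_0=y$ and $a_n=0$. We claim that
\begin{equation}\label{e:start}
\limsup\|F^a-F\|_2\leq2\eta^2+8\tau .
\end{equation}
Let $\mu'$ be the path measure associated with $T_n(y,0)$, and let $U(z)=T_m(y,z)-T_m(0,z)$. Decomposing the paths at time $m$ gives, for $\beta<\infty$,
\[
T_n(y,0)-T=\frac1\beta\log\int e^{\beta U(x_m)}d\mu=-\frac1\beta\log\int e^{-\beta U(x_m)}d\mu' .
\]
For $\beta=\infty$, it gives $U(x_m)\leq T_n(y,0)-T\leq U(x'_m)$, where $x$ and $x'$ are the two maximizers.

By (\ref{e:small}) and the description of $\mu'$ following (\ref{e:shear}), with probability tending to one we have $\mu(x_m\geq-y)\geq\frac12$ and $\mu'(x_m\leq2y)\geq\frac12$. On this event, (\ref{e:mono}) yields
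\[
U(-y)-\beta^{-1}\log2\ \leq\ T_n(y,0)-T\ \leq\ U(2y)+\beta^{-1}\log2 .
\]
By (\ref{e:shear}), $E[U(2y)]=-E[U(-y)]=\frac32\eta^2\sigma$ and $\Var\,U(z)\leq4\sigma_m^2$. Chebyshev's inequality therefore gives
\[
\liminf P\big(|T_n(y,0)-T|\leq(2\eta^2+8\tau)\sigma\big)\geq\tfrac78 .
\]
By Theorem \ref{t:joint} and (\ref{e:shear}), every subsequential limit of $(T_n(y,0)-T)/\sigma$ is Gaussian. Its standard deviation is the limit of $\|F^a-F\|_2$. A Gaussian variable with standard deviation larger than $t$ lies in $[-t,t]$ with probability at most $P(|N|\leq1)<\frac78$. This proves (\ref{e:start}).

\medskip\noindent{\it Step 5: conclusion.}
Fix $K$ with $\epsilon(K)\leq\frac1{16}$, and an integer $J\geq256K^2$. Neither depends on $M$. Apply Step 4 with $\eta=4K/J$. The variables $F^{(j+1)a}-F^{ja}$ all have the same law, so
\[
\limsup\|F^{Ja}-F\|_2\leq J(2\eta^2+8\tau)\leq\tfrac18+8J\tau .
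\]
Let $I_1=\{1,\dots,m-1\}$ and $w=K\sqrt{\sigma m}$. For $k\in I_1$ we have $Ja_k=4w(1-k/n)\geq\frac83w$, which exceeds $2w+\ell$ for large $n$. Step 2 then gives
\[
\limsup\mathcal{D}(I_1)\leq\tfrac14+8J\tau .
\]
By time reversal, the same bound holds for $I_3=\{n-m+1,\dots,n-1\}$. The Efron-Stein inequality for three independent blocks reads
\[
1=\Var(F)\leq\mathcal{D}(I_1)^2+\mathcal{D}(I_2)^2+\mathcal{D}(I_3)^2 .
\]
With (\ref{e:mid}), we obtain $1\leq2(\frac14+8J\tau)^2$. Hence $\tau\geq1/(20J)$, and we can take $C_0=20J$.
\end{proof}

\subsection{Proof of Theorem \ref{t:polymer}}

Choose an integer $M\geq3$ with $M^{1/5}>2C_0$. Suppose that $F_n$ converges in law to $N$. Proposition \ref{p:slow} gives $\sigma_{M^{j+1}}\leq2C_0\,\sigma_{M^j}$ for all large $j$, so $\sigma_{M^j}=O((2C_0)^j)$. This contradicts the bound $\sigma_{M^j}\geq c\,M^{j/5}$ of Lemma \ref{l:apriori}. Therefore $\limsup_nd_{Kol}(F_n,N)>0$.

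Since $F_n\in\CC$, Theorem \ref{t:rates} gives $E[F_n^3]\geq c\,d_{Kol}(F_n,N)$. The two assertions on the third moment follow. \qed

\end{document}
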